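\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\CC}{\mathbb{C}_\infty}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\Fb}{\overline{\mathbb{F}}_p}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\an}{\mathrm{an}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\im}{im}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmAA}{Theorem A$'$}
\newtheorem*{corB}{Corollary B}
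\newtheorem*{corC}{Corollary C}
\newtheorem*{propD}{Proposition D}
\theoremstyle{definition}
\newtheorem{dfx}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Monodromy of families of Drinfeld modules]{Arithmeticity of the monodromy\\ of families of Drinfeld modules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The analytic monodromy group of a subvariety of a Drinfeld modular variety is the stabilizer of an irreducible component of its preimage in the period domain. Breuer and Pink asked whether this group is arithmetic when the subvariety has positive dimension and its generic Drinfeld module has no extra endomorphisms. We prove that it always is. The essential case is that of curves in arbitrary rank. It follows that the preimage of such a subvariety has finitely many irreducible components. We also determine the monodromy group, up to commensurability, for arbitrary endomorphism rings.
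\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}

Let $F$ be a global function field of characteristic $p$, and let $A$ be the ring of its elements that are regular away from a fixed place $\infty$. Let $M$ be the moduli space of Drinfeld $A$-modules of rank $r$, with a sufficiently fine level structure, over the completed algebraic closure $\CC$ of $F_\infty$. Every component of $M^\an$ is a quotient $\Gamma\backslash\Omega$ of the \emph{Drinfeld period domain} $\Omega\subset\mathbb{P}^{r-1}$ by a congruence subgroup $\Gamma\subset\SL_r(F)$, see \cite{Dr}.

\begin{dfx}[Monodromy group]
Let $Z$ be an irreducible, locally closed algebraic subvariety of $\Gamma\backslash\Omega$. Its \emph{monodromy group} $\Delta$ is the stabilizer in $\Gamma$ of an irreducible component of the preimage of $Z$ in $\Omega$. We call $Z$ \emph{Hodge generic} if the Drinfeld module at its geometric generic point has endomorphism ring $A$.
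\end{dfx}

Suppose that $Z$ is Hodge generic and of positive dimension. In 2004 Breuer and Pink proved that $\Delta$ is Zariski dense in $\SL_r$ and has open closure in the finite adelic points of $\SL_r$ \cite[Theorem 1.1 and Proposition 5.3]{BP}. This result is used in the work of Breuer \cite{Br} and Hubschmid \cite{Hu} on the Andr\'e--Oort conjecture for $M$. It does not determine the discrete group, and Breuer and Pink asked whether $\Delta$ is \emph{arithmetic}, that is, of finite index in $\Gamma$ \cite[Question 1.2]{BP}. For $r=2$ the question is trivial. No answer seems to have appeared in print for any $r\geq3$.

Over the complex numbers the corresponding question goes back to Griffiths and Schmid \cite{GS}, and its answer is negative: see Deligne--Mostow \cite{DM}, Nori \cite{No} and Brav--Thomas \cite{BT}. We show that such thin monodromy groups do not occur for Drinfeld modules.

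\subsection{Setting and conventions}

We normalize the absolute value by $|a|=\#(A/aA)$, write $\calO$ for the valuation ring of $F_\infty$, and fix a nonconstant $T\in A$. The letter $\tau$ denotes $x\mapsto x^p$.

Put $V=F^r$, and let $L\subset V$ be the $\Gamma$-stable $A$-lattice that belongs to our component of $M$. A subscript $\infty$ on an $F$-vector space means extension of scalars to $F_\infty$. We write $\|\cdot\|$ for the maximum norm on $V_\infty$ and for the induced norms on its dual and its quotients. A $\CC$-point of $\Omega$ is an injective $F_\infty$-linear map $\omega\colon V_\infty\to\CC$, taken up to scalars, and its Drinfeld module has period lattice $\omega(L)$.

Analytic spaces are Berkovich spaces. Every $x\in\Omega$ then defines a norm $|v|_x=|\omega(v)|_x$ on $V_\infty$, up to scalars. The symbols $\lesssim$ and $\asymp$ denote inequality and equality up to positive constant factors.

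\subsection{Main results}

The question of Breuer and Pink has a positive answer, with no restriction on $A$, $p$, the rank or the dimension.

\begin{thmA}
The monodromy group of a Hodge generic subvariety $Z\subset\Gamma\backslash\Omega$ of positive dimension has finite index in $\Gamma$.
\end{thmA}

Extra endomorphisms are handled by changing the coefficient ring.

\begin{thmAA}
Let $Z\subset\Gamma\backslash\Omega$ be irreducible of positive dimension, and let $F'$ be the fraction field of the endomorphism ring at its geometric generic point. Then $\Delta$ is commensurable with $\Gamma\cap\SL_{F'}(V)$.
\end{thmAA}

In geometric terms, Theorem A reads as follows.

\begin{corB}
Let $Z$ be as in Theorem A.
\begin{itemize}
\item[(i)] The preimage of $Z$ in $\Omega$ has finitely many irreducible components.
\item[(ii)] It is irreducible, provided that the preimage of $Z$ in $\Gamma'\backslash\Omega$ is irreducible for every congruence subgroup $\Gamma'\subset\Gamma$.
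\end{itemize}
\end{corB}

\begin{corC}
For $r\geq3$, a nonzero Drinfeld modular form of rank $r$ is either a unit or a finite product of irreducible elements in the ring of analytic functions on $\Omega$.
\end{corC}

All four statements are proven in Section \ref{sec:main}. They reduce to the case of a curve, whose points at infinity give unipotent elements of $\Delta$. Combining such elements with Zariski density is an established route to arithmeticity. Singh and Venkataramana \cite{SV} use it for hypergeometric groups, and Mondello and Salvati Manni \cite{MSM} for complete intersections of small codimension in Siegel modular varieties. Their arguments need transvections, while the criteria of \cite{Ti,Ve} need lattices in full unipotent radicals. A cusp of a family of Drinfeld modules may provide neither. We show that it provides a unipotent group of the kind that appears in the next statement (Proposition \ref{prop:criterion} below).

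\begin{propD}
Let $r\geq3$, let $\Delta\subset\SL(L)$ be Zariski dense and let $0\neq W\subsetneq V$ be a subspace. Let $\fu\subset\Hom(V/W,W)$ be an $F$-subspace with $\fu\cdot v=W$ for all $v\notin W$, and suppose that $\Delta$ contains a finite-index subgroup of $(1+\fu)\cap\SL(L)$. Then at least one of the following holds.
\begin{itemize}
\item[(i)] $\Delta$ has finite index in $\SL(L)$.
\item[(ii)] $r=2\dim W$, and any two distinct $\Delta$-translates of $W$ are complementary.
\end{itemize}
\end{propD}

To exclude (ii) we return to the geometry of the curve and use potential theory on its preimage in $\Omega$.

\subsection{Structure of the paper}

In Section \ref{sec:curves} we reduce to curves and describe the periods near a cusp.

In Section \ref{sec:local} we study the monodromy group of a cusp.

In Section \ref{sec:compl} we show that alternative (ii) of Proposition D cannot hold at every cusp.

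In Section \ref{sec:main} we deduce the main results, and in Section \ref{sec:examples} we give two examples.

Section \ref{sec:criterion} contains the proof of Proposition D, which is pure group theory.

Appendix \ref{app} proves a statement of Manin--Mumford type for the adjoint of a Drinfeld module, which is used in Section \ref{sec:local}.

\section{Curves, coverings and cusps}\label{sec:curves}

\subsection{Reduction to curves}\label{ssc:reduction}

Removing a nowhere dense analytic subset does not disconnect a smooth connected analytic space. So $\Delta$ is unchanged when $Z$ is replaced by a dense open subset, and we may take $Z$ smooth.

Let $Z$ be as in Theorem A. Its points with extra endomorphisms lie on countably many proper subvarieties. As $\CC$ is uncountable, some point of $Z$ has endomorphism ring $A$. Endomorphism rings can only grow under specialization, so an irreducible curve in $Z$ through this point is Hodge generic. The monodromy group of this curve is Zariski dense by \cite[Proposition 5.3]{BP}, and it is conjugate to a subgroup of that of $Z$. After normalizing the closure of the curve, we are in the following situation, which we keep through Section \ref{sec:compl}.

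\begin{itemize}
\item[(S)] $X$ is a smooth connected affine curve with a finite morphism to $\Gamma\backslash\Omega$, and $\Xi$ is a connected component of $X^\an\times_{\Gamma\backslash\Omega}\Omega$. The stabilizer $\Delta\subset\Gamma$ of $\Xi$ is Zariski dense in $\SL(V)$.
\end{itemize}

We are free to replace $\Gamma$ by a smaller congruence subgroup and $X$ by the corresponding finite cover, since this leaves $\Xi$ unchanged. In particular, we assume that the $T$-torsion of the family $\varphi$ of Drinfeld modules over $X$ is rational.

We recall some standard facts. For (c) see \cite{BPR} and \cite{CTT}.

\begin{itemize}
\item[(a)] The map $\Xi\to X^\an$ is an \'etale Galois covering with group $\Delta$. Hence the preimage of a compact set lies in $\Delta\cdot\calK$ for some compact $\calK\subset\Xi$.
\item[(b)] The map $\Xi\to\Omega$ is finite. Hence a subset of $\Xi$ is relatively compact if and only if the norms $|\cdot|_x$ of its points, suitably scaled, are uniformly equivalent to $\|\cdot\|$. On such a subset there are, by the ultrametric inequality, only finitely many functions $\log(|v|_x/|v'|_x)$ up to additive constants.
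\item[(c)] The set $\Xi\setminus\Xi(\CC)$ has a canonical path metric. If $g\neq0$ is an analytic function, then $\log|g|$ is locally constant outside a locally finite graph. It is piecewise affine with integral slopes, and at each point of $\Xi\setminus\Xi(\CC)$ its outgoing slopes add up to zero. An \'etale map of curves multiplies lengths by its local degree.
\end{itemize}

We call a function on $\Xi$ \emph{harmonic} if it is locally a constant plus a real linear combination of functions $\log|g|$ with $g$ invertible. By (c), a harmonic function that attains its maximum is constant.

\subsection{Periods near a cusp}

Around the points at infinity of $X$ we choose small disjoint closed discs $D$, each with a coordinate $t$ centred at that point and satisfying $|t|\leq1/p$. A \emph{cusp} is a connected component $\calD$ of the preimage in $\Xi$ of one of the punctured discs $D^*$. The function $s=-\log|t|$ is the \emph{depth}. There are finitely many $\Delta$-orbits of cusps, and there is at least one.

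The next statement is a convergent form of Tate uniformization \cite[\S7]{Dr}.

\begin{prop}[Shape of a cusp]\label{prop:cusp}
After shrinking $\Gamma$ and the discs, every cusp $\calD$ has a subspace $W\subset V$ of dimension $k$, with $0<k<r$, and a normalization of $\omega$ that is compatible with the stabilizer of $\calD$, such that the following hold.
\begin{itemize}
\item[(i)] For $w\in W_\infty$, the period $\omega(w)$ is a holomorphic function $w(t)$ on $D$ of constant absolute value. The values $w(0)$ with $w\in L\cap W$ form the lattice of a Drinfeld module $\psi$ of rank $k$.
\item[(ii)] The quotient norm $\delta_x$ of $|\cdot|_x$ on $(V/W)_\infty$ satisfies $\delta_x\asymp s^{1/k}\|\cdot\|$, uniformly for $x\in\calD$.
\item[(iii)] The stabilizer of $\calD$ in $\Delta$ is $1+U$, for an additive subgroup $U$ of $\Hom(V/W,W)$.
\item[(iv)] Let $e^W_t$ be the exponential of the lattice $\omega(L\cap W)$. For $v\in L\setminus W$, the function $\lambda_v=e^W_t(\omega(v))$ is meromorphic on $D$ and has a pole at $t=0$.
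\end{itemize}
\end{prop}

\begin{proof}
Trivialize the line bundle of $\varphi$ on $D^*$ by a nonzero $T$-torsion section whose order at $t=0$ is maximal. This normalizes $\omega$. We have $\varphi_T(z)=Tz\prod_\alpha(1-z/\alpha)$, where $\alpha$ runs over the nonzero $T$-torsion sections. All $1/\alpha$ are holomorphic on $D$, and one of them is $1$. The recursion given by $\varphi_T(e_t(z))=e_t(Tz)$ shows that the exponential $e_t(z)$ of $\varphi$ is analytic on $D\times\mathbb{A}^1$. So all $\varphi_a$ have holomorphic coefficients, and at $t=0$ they define a Drinfeld module $\psi$ of some rank $k\geq1$. Since $X$ is finite over $M$, we have $k<r$.

(i) We have $\partial_ze_t=1$. Therefore, for each $R$ and all small $t$, the zeros of $e_t$ in $|z|\leq R$ are exactly the holomorphic continuations of the zeros of $e_0$ in that disc. Take an orthogonal $\FF_p[T]$-basis $(w_i)$ of the lattice of $\psi$. Shrink $D$ so that the above holds for $R=\max|w_i|$ and so that $|w_i(t)-w_i(0)|<|w_i(0)|$. Then $w\mapsto w(t)$ is an $A$-linear isometry onto a saturated sublattice of $\ker e_t$. On the connected space $\calD$, this sublattice is $\omega(L\cap W)$ for a fixed $W$. Moreover, the shortest vector of $L\setminus W$ becomes arbitrarily long as $t\to0$.

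(ii) Fix $x\in\calD$. Successive minima give an orthogonal $\FF_p[T]$-basis of $L$ that consists of a basis of $L\cap W$ followed by vectors $v_1,v_2,\dots$ of nondecreasing length. If $N\subset L$ is a sublattice with exponential $e_N$, and $z\in V_\infty$ is shortest in its class modulo $N$, then
\begin{equation}\label{eq:size}
\log|e_N(\omega(z))|_x=\log|z|_x+\sum_{l\in N,\ 0<|l|_x<|z|_x}\log\frac{|z|_x}{|l|_x}.
\end{equation}
For $N=L\cap W$ and long $z$, the right side is $\asymp|z|_x^k$. In particular, $\log|\lambda_v|_x\asymp\delta_x(v)^k$ for all $v\in L\setminus W$.

Apply \eqref{eq:size} to $N=L$ and $z=v_i/T$. The right side is $\gtrsim|v_i|_x^k$, and for $i=1$ it is $\asymp|v_1|_x^k$. The left side is $\log|\alpha|$ for a $T$-torsion section $\alpha$. This section is large, so it has a pole and $\log|\alpha|\asymp s$. Hence $|v_i|_x\asymp s^{1/k}$ for all $i$.

It follows that $\log|\lambda_{v_i}|_x\leq Cs$ for a constant $C$. It also follows that the number of classes $v\in L/(L\cap W)$ with $\log|\lambda_v|_x\leq(C+1)s$ is bounded independently of $x$. The $\lambda_v$ are the zeros of the series $e_t\circ(e^W_t)^{-1}$, whose coefficients are holomorphic on $D$. So these boundedly many values of $\log|\lambda_v|_x$ are slopes of an initial part of its Newton polygon, of bounded length. For small $t$, such slopes are given by finitely many affine functions of $s$. After shrinking $D$, there is therefore a number $C'\in(C,C+1)$ that none of the continuous functions $s^{-1}\log|\lambda_v|$ takes as a value.

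Since $\calD$ is connected, the finite set
\[
\Sigma=\{v\in L/(L\cap W)\ :\ \log|\lambda_v|_x<C's\}
\]
does not depend on $x$. It contains the orthogonal basis $(v_i)$ attached to each $x$, and (ii) follows.

(iii) The stabilizer of $\calD$ is trivial on $W$ and permutes $\Sigma$, so it acts on $V/W$ through a finite group. Passing to a small enough congruence subgroup makes these finite groups trivial.

(iv) By (iii), $\lambda_v$ descends to $D^*$, and $1/\lambda_v$ tends to $0$ with $t$.
\end{proof}

We call $W$ the \emph{subspace of the cusp} $\calD$.

\section{Monodromy at infinity}\label{sec:local}

The group $U$ of Proposition \ref{prop:cusp} is a priori only an $\FF_p$-vector space. In this section we find a large $F$-linear structure in it. For the inertia group acting on Tate modules over a local field, related results are due to Mornev \cite{Mo} and Mornev--Pink \cite{MP}. The role of polar parts, and of the endomorphisms of the reduction, already appears in \cite{MP}. Here we need the discrete group $U$ itself, which its adelic closure does not determine.

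\begin{dfx}[Admissible elements and cuspidal subspaces]\label{dfx:cuspidal}
Let $\Delta$ be a subgroup of $\SL(L)$. An element $u\in\End(V)$ with $u^2=0$ is \emph{admissible} if $\{a\in A:1+au\in\Delta\}$ has finite index in $A$. For a subspace $0\neq W\subsetneq V$, the admissible elements of $\Hom(V/W,W)$ form an $F$-subspace $\fu_W$. We call $W$ \emph{cuspidal} if $\fu_W\cdot v=W$ for every $v\in V\setminus W$.
\end{dfx}

\subsection{Characters of a lattice}\label{ssc:char}

The \emph{adjoint} of $f=\sum f_i\tau^i$ is $f^*=\sum\tau^{-i}f_i$. Taking adjoints is an anti-isomorphism between the skew fields $\CC(\!(\tau^{-1})\!)$ and $\CC(\!(\tau)\!)$, and it preserves $\CC[\tau^{\pm1}]$.

Let $\psi$ be a Drinfeld module over $\CC$ with lattice $\Lambda$ and exponential $e$. Let $\widehat\Lambda=\Hom(\Lambda,\FF_p)$, a compact group. For $\chi\in\widehat\Lambda$ put
\[
c_\chi=-\sum_{0\neq w\in\Lambda}\frac{\chi(w)}{w}.
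\]
The following is a form of Poonen's duality \cite{Po}.

\begin{lm}[Characters and Artin--Schreier equations]\label{lm:char}
The map $\chi\mapsto c_\chi$ is additive, continuous and injective. Moreover:
\begin{itemize}
\item[(i)] there is an entire additive function $y_\chi$ with $y_\chi|_\Lambda=\chi$ and $y_\chi-y_\chi^p=c_\chi e$;
\item[(ii)] if $f\in\End(\psi)$, acting on $\Lambda$, then $c_{\chi\circ f}=f^*(c_\chi)$.
\end{itemize}
\end{lm}

\begin{proof}
Additivity and continuity are clear. Suppose $\chi(w_0)=1$, and let $e_\chi$ be the exponential of $\ker\chi$. Then $c_\chi=\sum_{\chi(w)=1}1/w=1/e_\chi(w_0)\neq0$. Put $y_\chi=c_\chi e_\chi$. The two sides of the equation in (i) have the same zeros and the same derivative, so they agree.

For (ii), let $f_0$ be the constant term of $f$. There is an additive polynomial $g$ with $c_\chi f(x)-f^*(c_\chi)x=g(x)-g(x)^p$. The additive function $y_\chi(f_0z)-g(e(z))-y_{\chi\circ f}(z)$ vanishes on $\Lambda$, so it equals $G(e(z))$ with $G$ entire and additive. Then $G(x)-G(x)^p=(f^*(c_\chi)-c_{\chi\circ f})x$. Comparing growth gives $G=0$.
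\end{proof}

\subsection{The monodromy group of a cusp}

Let $\calD$, $W$, $\psi$ and $U$ be as in Proposition \ref{prop:cusp}, and identify $L\cap W$ with the lattice $\Lambda$ of $\psi$. The field $K=\End(\psi)\otimes_AF$ acts on $W$. Recall that $K\otimes_FF_\infty$ is a field.

\begin{thm}[The subspace of a cusp is cuspidal]\label{thm:local}
There is a $K$-subspace $B\subset\Hom_F(V/W,K)$, whose elements have no common zero other than $0$, such that $B\otimes_KW\subset\fu_W$. In particular, $W$ is cuspidal.
\end{thm}

\begin{proof}
Apply Lemma \ref{lm:char} to the lattices $\{w(t):w\in\Lambda\}$. We obtain functions $c_\chi(t)$ holomorphic on $D$ and functions $y_\chi$ analytic on $D\times\mathbb{A}^1$. Let $\sum_{i\leq h}g_i(t)\tau^i$ be the action of $T$ on the corresponding Drinfeld modules, so that $g_h(0)\neq0$. Part (ii) of the lemma gives
\[
g_hc_\chi=c_{T\chi}^{p^h}-\sum_{i<h}(g_ic_\chi)^{p^{h-i}}.
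\]
For $j\geq1$, the coefficient of $t^j$ on the right involves only Taylor coefficients of index at most $j/p$. Also $c_{T\chi}(0)=\psi_T^*(c_\chi(0))$, and $\tau^h\psi_T^*\in\CC[\tau]$. By induction on $j$,
\begin{equation}\label{eq:taylor}
c_\chi(t)=\sum_{j\geq0}Q_j(c_\chi(0))\,t^j,\qquad\text{with $Q_j\in\CC[\tau]$ independent of $\chi$ and $Q_0=1$.}
\end{equation}

For a meromorphic function $f=\sum f_jt^j$ and an integer $m>0$ prime to $p$, put
\[
\res_m(f)=\sum_{i\geq0}(f_{-mp^i})^{1/p^i}.
\]
Suppose that $f=y-y^p$ with $y$ analytic on $D^*$. Then $y$ is meromorphic, and the sum telescopes to $0$.

Choose $v_1,\dots,v_d\in L$ that form a basis of $V/W$, and embed $U$ in $\Lambda^d$ by $u\mapsto(u(v_i))_i$. Define
\[
\calS=\Big\{(\chi_i)\in\widehat\Lambda^d\ :\ \res_m\Big(\sum_ic_{\chi_i}\lambda_{v_i}\Big)=0\text{ for all }m\Big\}.
\]
If $(\chi_i)$ vanishes on $U$, then $y=\sum_iy_{\chi_i}(\omega(v_i))$ is invariant under $1+U$. So $y$ descends to $D^*$, and $y-y^p=\sum_ic_{\chi_i}\lambda_{v_i}$. Thus $U^\perp\subset\calS$, that is, $U\supset\calS^\perp$.

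By \eqref{eq:taylor}, the group $\calS$ is defined by finitely many equations in the $c_{\chi_i}(0)$ with coefficients in $\CC[\tau^{\pm1}]$. Proposition \ref{prop:MM} provides a $K$-subspace $B\subset K^d=\Hom_F(V/W,K)$ such that $\calS^\perp$ is commensurable with $\Lambda^d\cap(B\otimes_KW)$. Hence $B\otimes_KW\subset\fu_W$.

Suppose that $B$ vanishes on $v=\sum a_iv_i$, where the $a_i\in A$ are not all zero. Then $(a_i\chi)_i\in\calS$ for all $\chi$ in a finite-index subgroup of $\widehat\Lambda$. The function $y_\chi(\omega(v))-\sum_iy_{a_i\chi}(\omega(v_i))$ descends to $D^*$. So $\res_m(c_\chi\lambda_v)=0$ for all $m$ and infinitely many $\chi$.

Write the order of the pole of $\lambda_v$ as $mp^n$ with $p\nmid m$. By \eqref{eq:taylor}, $\res_m(c_\chi\lambda_v)=Q(c_\chi(0))$ for some $Q\in\CC[\tau^{\pm1}]$. Only the leading term of $c_\chi\lambda_v$ contributes to the coefficient of $\tau^{-n}$ in $Q$, so $Q\neq0$. Thus $Q$ has finite kernel, which contradicts the injectivity of $\chi\mapsto c_\chi(0)$.
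\end{proof}

\section{Curves with complementary cusps}\label{sec:compl}

This section is devoted to the case left open by Proposition D.

\begin{thm}[Cusps cannot all be complementary]\label{thm:compl}
In situation \emph{(S)}, let $r=2k\geq4$. It is impossible that the subspace of every cusp has dimension $k$ and is complementary to each of its other $\Delta$-translates.
\end{thm}

We assume the contrary throughout the section. Fix the subspace $W$ of a cusp. Let $\Delta_W$ be its stabilizer in $\Delta$, and let $N_W=\Delta\cap(1+\Hom(V/W,W))$.

\begin{lm}[First consequences]\label{lm:first}
\begin{itemize}
\item[(i)] The subspace $W'$ of any cusp is equal or complementary to $W$.
\item[(ii)] If $1+u\in N_W$ and $u\neq0$, then $u\colon V/W\to W$ is bijective.
\item[(iii)] $N_W$ has finite index in $\Delta_W$.
\end{itemize}
\end{lm}

\begin{proof}
(i) Suppose that $W'\neq W$ and $W\cap W'\neq0$. For $1+u\in N_W$, the subspace $(1+u)W'$ meets $W'$ nontrivially, so it equals $W'$. Then $\fu_W\cdot W'\subset W\cap W'$, although $W$ is cuspidal.

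(ii) Let $W'\neq W$ be a translate of $W$. Then $(1+u)W'\neq W'$. These two subspaces are therefore complementary, and $u$ is injective on $W'$.

(iii) By (ii) we have $\dim\fu_W\leq k$. So in Theorem \ref{thm:local} we have $\dim_KB=1$, and $V/W$ embeds in $K$. Thus $W$ is a $K$-line and $\fu_W=Ku_0$ for a bijection $u_0$. The group $\Delta_W$ normalizes $\fu_W$. Hence it normalizes the fields $K\subset\End(W)$ and $u_0^{-1}Ku_0\subset\End(V/W)$. A subgroup of finite index acts on $W$ and on $V/W$ by elements of these fields that preserve a lattice. There are finitely many such elements, because $K\otimes_FF_\infty$ is a field.
\end{proof}

\subsection{Poisson kernels}

Fix a Haar measure on $V_\infty$, and let $B_x(R)$ be the ball $\{v:|v|_x\leq R\}$. For $0\neq\xi\in V_\infty^\vee$ and $x\in\Xi$ put
\[
R_\xi(x)=\min\{|v|_x:|\xi(v)|>1\},\qquad
\Phi_\xi(x)=\int_0^{R_\xi(x)}\vol B_x(R)\,\frac{dR}{R}.
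\]
The number $\Phi_\xi(x)$ is positive and does not depend on the scaling of $|\cdot|_x$. We have $\Phi_{\gamma\xi}(\gamma x)=\Phi_\xi(x)$ for $\gamma\in\Delta$, and $\Phi_\xi(x)\asymp\vol B_x(R_\xi(x))$. In particular, $\Phi_\xi\asymp\|\xi\|^{-r}$ on any compact set.

\begin{lm}[Properties of $\Phi_\xi$]\label{lm:poisson}
\begin{itemize}
\item[(i)] $\Phi_\xi$ is harmonic.
\item[(ii)] We have $\Phi_\xi\asymp s\|\xi\|^{-r}$, uniformly for $\xi\in W_\infty^\perp$ and on all cusps with subspace $W$.
\item[(iii)] For fixed $\xi\in W^\perp\subset V^\vee$, we have $\Phi_\xi\lesssim1/s$, uniformly on all other cusps.
\end{itemize}
\end{lm}

\begin{proof}
(i) Let $\varepsilon$ be a complex character of $F_\infty$ that is trivial on $\calO$ but on no larger fractional ideal. Let $x$ vary in a compact set, and choose an $\calO$-lattice $\mathcal{B}$ that contains all the balls $B_x(R_\xi(x))$. The integral of $\varepsilon\circ\xi$ over $\mathcal{B}\cap B_x(R)$ equals $\vol B_x(R)$ if $R<R_\xi(x)$, and it vanishes otherwise. By Fubini's theorem,
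\[
\Phi_\xi(x)=-\int_{\mathcal{B}}\log|v|_x\cdot\varepsilon(\xi(v))\,dv.
\]
As $\varepsilon\circ\xi$ has integral zero over $\mathcal{B}$, we may replace $|v|_x$ by $|v|_x/|v_0|_x$ for a fixed $v_0\neq0$. Now take real parts and use fact (b).

(ii), (iii) On a cusp, Proposition \ref{prop:cusp}(i),(ii) gives $\vol B_x(R)\asymp R^r/s$. This estimate is invariant under $\Delta$, so it is uniform over all cusps.

If the cusp has subspace $W$, then $R_\xi(x)\asymp s^{1/k}/\|\xi\|$. Such cusps form finitely many $\Delta_W$-orbits, and $\Delta_W$ acts on $W^\perp$ through a finite group. This gives (ii).

If the cusp has subspace $W'\neq W$, then $\xi$ does not vanish on $W'$, by Lemma \ref{lm:first}(i). The lattice $L\cap W'$ is generated by vectors of uniformly bounded length. The nonzero elements of the fractional ideal $\xi(L)$ are bounded away from $0$. So $R_\xi(x)\lesssim1$, which gives (iii).
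\end{proof}

\subsection{Bounded distortion}

Let $Y$ be a subspace of $V$ or of $V^\vee$. We say that $Y$ has \emph{bounded distortion} if $\|\gamma y\|\asymp\|\gamma y'\|$, uniformly for $\gamma\in\Delta$ and unit vectors $y,y'\in Y_\infty$.

\begin{lm}[Cusps have bounded distortion]\label{lm:distortion}
Both $W^\perp$ and $W$ have bounded distortion.
\end{lm}

\begin{proof}
Let $\xi,\xi'\in W^\perp$ be unit vectors. By Lemma \ref{lm:poisson}(ii), there is a constant $C$ independent of $\xi,\xi'$ such that $H=\Phi_\xi-C\Phi_{\xi'}$ is negative on all cusps with subspace $W$. The function $H$ is harmonic and $N_W$-invariant.

Suppose that the set $\{H\geq\eta\}$ is nonempty for some $\eta>0$. On this set $\Phi_\xi\geq\eta$. By Lemma \ref{lm:poisson}(iii) it lies over a compact subset of $X^\an$, hence in $\Delta\cdot\calK$ with $\calK$ compact. If it meets $\gamma^{-1}\calK$, then $\|\gamma\xi\|$ is bounded. The orbit $\Delta\xi$ lies in a lattice, so there are finitely many possibilities for $\gamma\xi$. The stabilizer of $\xi$ lies in $\Delta_W$, because $\ker\xi$ contains no other translate of $W$. By Lemma \ref{lm:first}(iii), the set $\{H\geq\eta\}$ is compact modulo $N_W$. Then $H$ attains a positive maximum and is constant, which is absurd.

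So $\Phi_\xi\leq C\Phi_{\xi'}$ on $\Xi$. Evaluating along a $\Delta$-orbit gives $\|\gamma\xi'\|\lesssim\|\gamma\xi\|$, and this extends to $W^\perp_\infty$ by continuity. Thus $W^\perp$ has bounded distortion, and so does each of its translates.

Let $\sigma_1\geq\dots\geq\sigma_r$ be the singular values of $\gamma\in\Delta$ on $V^\vee_\infty$, that is, the absolute values of its elementary divisors. Fix finitely many translates of $W^\perp$ that span $V^\vee$. One of them contains a unit vector that $\gamma$ stretches by a factor $\gtrsim\sigma_1$. Like every $k$-plane, it also contains over $F_\infty$ a unit vector that is stretched by at most $\sigma_k$. So $\sigma_1\asymp\sigma_k$. The same argument for $\gamma^{-1}$ gives $\sigma_{k+1}\asymp\sigma_r$.

Since $\det\gamma=1$, the Cartan decomposition now gives a number $a\geq1$ and a $k$-plane $E\subset V_\infty$ with
\[
\|\gamma v\|\asymp\max\big(a\|v\bmod E\|,\ a^{-1}\|v\|\big),\qquad
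\|\gamma\xi\|\asymp\max\big(a\|\xi|_E\|,\ a^{-1}\|\xi\|\big)
\]
for all $v\in V_\infty$ and $\xi\in V^\vee_\infty$, with constants independent of $\gamma$. On unit balls, the maps $W_\infty\to V_\infty/E$ and $E\to V_\infty/W_\infty$ have the same cokernel, so they have the same singular values. The transpose of the second map is $W^\perp_\infty\to E^\vee$. Hence the largest and the smallest stretching factors of $\gamma$ on $W_\infty$ are comparable to those on $W_\infty^\perp$.
\end{proof}

\subsection{A Liouville argument}

\begin{proof}[Proof of Theorem \ref{thm:compl}]
Since $k\geq2$, we can choose independent vectors $w_1,w_2\in W$. Put $f=\omega(w_1)/\omega(w_2)$. By Lemma \ref{lm:distortion}, $f$ is bounded on the preimage of each compact subset of $X^\an$. The vectors of $V\otimes_F\CC$ on which $\omega$ vanishes identically along $\Xi$ form a proper $\Delta$-stable subspace. This subspace is zero by Zariski density, so $f$ is not constant.

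Let $g=f-f(x_0)$ for a point $x_0\in\Xi(\CC)$. Start near $x_0$ and follow a path along which $\log|g|$ increases with slope at least $1$. By fact (c) the path can always be continued, and so we obtain a ray $\ell$ that leaves every compact subset of $\Xi$. We derive a contradiction in three steps.

\emph{Step 1: $\ell$ has finite length.} Since $|g|$ increases along $\ell$, it suffices to bound $|f|$ at a cofinal set of points of $\ell$. We have such a bound unless $\ell$ eventually stays in a single cusp and has unbounded depth there. Let $W'$ be the subspace of that cusp. If $W'=W$, then $|f|$ is constant on it.

Otherwise $w_1,w_2\notin W'$, and $|w_2|_x\geq\delta_x(w_2)\gtrsim s^{1/k}$. Where $|w_1|_x>\delta_x(w_1)$, the number $|w_1|_x$ is the norm of a vector of $W'_\infty$. These norms form a countable set independent of $x$, so $|w_1|_x$ is locally constant there. Therefore, along $\ell$, the number $|w_1|_x$ is at most the maximum of its initial value and of the values taken so far by $\delta_x(w_1)$. At the points where $s$ reaches a new maximum we get $|w_1|_x\lesssim s^{1/k}$, and so $|f|\lesssim1$.

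\emph{Step 2: the depth is bounded along $\ell$.} Let $\calD$ be a cusp with subspace $W'$, and fix $v\in L\setminus W'$. The local degree of $\calD\to D^*$ at $x$ is the order of the stabilizer of $x$. An element $1+u$ of this stabilizer preserves $|\cdot|_x$, so $|u(v)|_x\leq\delta_x(v)$. By Lemma \ref{lm:first}(ii), applied to $W'$, the element $u$ is determined by $u(v)\in L\cap W'$. So the local degree is $\lesssim\delta_x(v)^k\asymp s$.

The function $s$ is $1$-Lipschitz on $D^*$. By fact (c), $\log s$ is therefore Lipschitz on $\calD$, with a constant that can be taken to be the same for all cusps. Now use Step 1.

\emph{Step 3: conclusion.} By Step 2, $\ell\subset\Delta\cdot\calK$ with $\calK$ compact. By fact (b), the functions $\log(|v|_x/|v'|_x)$ have uniformly bounded slopes on $\calK$, and hence on $\Delta\cdot\calK$. By Step 1, they vary by a uniformly bounded amount along $\ell$. By fact (b) again, $\ell$ is relatively compact. This is a contradiction.
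\end{proof}

\section{Arithmeticity of monodromy groups}\label{sec:main}

We can now put together the three ingredients:
\begin{itemize}
\item the subspace of a cusp is cuspidal (Theorem \ref{thm:local});
\item a cuspidal subspace forces arithmeticity, unless its translates are pairwise complementary (Proposition \ref{prop:criterion});
\item this exception cannot occur at every cusp (Theorem \ref{thm:compl}).
\end{itemize}

\begin{proof}[Proof of Theorem A]
If $r=2$, then $Z$ is dense in $\Gamma\backslash\Omega$ and $\Delta=\Gamma$. Let $r\geq3$. By Section \ref{ssc:reduction} we may assume (S). Suppose that $\Delta$ has infinite index. By Theorem \ref{thm:local} and Proposition \ref{prop:criterion}, the subspace of every cusp has dimension $r/2$ and is complementary to each of its other translates. This contradicts Theorem \ref{thm:compl}.
\end{proof}

\begin{proof}[Proof of Theorem A$'$]
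Let $A'$ be the integral closure of $A$ in $F'$. Over a suitable finite cover $Z'$ of a dense open subset of $Z$, the family is isogenous to a family of Drinfeld $A'$-modules of rank $r/[F':F]$ with level structure. Its generic endomorphism ring is $A'$. After shrinking, $Z'$ is finite over a smooth Hodge generic subvariety $Z''$ of the moduli space for $A'$.

A connected smooth analytic space has only finitely many irreducible components above it in a finite cover. So the monodromy group of the period lattices over $Z'$ has finite index in that of $Z$ and in that of $Z''$. Apply Theorem A to $Z''$.
\end{proof}

\begin{proof}[Proof of Corollary B]
The irreducible components of the preimage are indexed by $\Gamma/\Delta$, which proves (i). For (ii) we may assume $r\geq3$. Then $\Delta$ contains a normal congruence subgroup $\Gamma'$ of $\Gamma$, by the congruence subgroup property \cite{BMS}. The preimage of $Z$ in $\Gamma'\backslash\Omega$ has $[\Gamma:\Delta]$ irreducible components, so $\Delta=\Gamma$.
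\end{proof}

\begin{proof}[Proof of Corollary C]
A subvariety with generic endomorphism field $F'\neq F$ has dimension at most $r/[F':F]-1<r-2$. So every irreducible divisor in $\Gamma\backslash\Omega$ is Hodge generic. The zero divisor of a modular form is algebraic, hence its preimage in $\Omega$ has finitely many components. Their number, counted with multiplicities, bounds the number of non-units in any factorization.
\end{proof}

Two questions remain.
\begin{itemize}
\item[(1)] Can $[\Gamma:\Delta]$ be bounded in terms of $\Gamma$ and the degree of $Z$?
\item[(2)] Does the analogue of Theorem A hold for compact arithmetic quotients of $\Omega$, where there are no cusps?
\end{itemize}

\section{Examples}\label{sec:examples}

\subsection{Trinomial families}

Let $A=\FF_q[T]$, let $0<k<r$ be coprime, and consider the one-parameter family
\[
\varphi_T(z)=Tz+\theta z^{q^k}+z^{q^r},\qquad\theta\in\mathbb{A}^1,
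\]
with a level structure added. At $\theta=0$ the endomorphism field is $\FF_{q^r}(T)$, so the generic one is $F'=\FF_{q^e}(T)$ with $e\mid r$. At $\theta=\infty$ the subspace $W$ of a cusp has dimension $k$. The field $F'$ commutes with a finite-index subgroup of $\Delta$, hence with $\fu_W$, and so it preserves $W$. Thus $e\mid k$, and $e=1$. By Theorem A the monodromy group is commensurable with $\SL_r(\FF_q[T])$.

\subsection{Modular curves in higher rank}

Let $F'/F$ be an extension of degree $k\geq2$ with a single place above $\infty$. A Drinfeld modular curve for $F'$ maps to the moduli space of $A$-modules of rank $2k$. Its monodromy group lies virtually in $\SL_2(F')$, which contains no transvection of $V$. The subspaces of its cusps are $F'$-lines, so they are pairwise complementary, and the function $f$ of Section \ref{sec:compl} is constant. Hence Theorem \ref{thm:compl} fails without Zariski density.

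\section{A criterion for arithmeticity in $\SL_r(A)$}\label{sec:criterion}

In this section $r\geq3$, and $\Delta$ is any Zariski dense subgroup of $\SL(L)$. We use the terms of Definition \ref{dfx:cuspidal}.

\begin{prop}[Cuspidal subspaces force arithmeticity]\label{prop:criterion}
Let $W$ be a cuspidal subspace. Then $\Delta$ has finite index in $\SL(L)$, unless $r=2\dim W$ and any two distinct $\Delta$-translates of $W$ are complementary.
\end{prop}

Put $k=\dim W$ and $d=r-k$. The subspace $W$ is cuspidal exactly when no pair of nonzero elements $v\in V/W$, $\eta\in W^\vee$ satisfies $\eta(\fu_W\cdot v)=0$. This condition is symmetric, so $W^\perp$ is cuspidal for the dual action. Passing to the dual exchanges $k$ and $d$.

\begin{lm}[Products of admissible elements]\label{lm:products}
Let $u$ and $u'$ be admissible.
\begin{itemize}
\item[(i)] If $u'u=0$, then $uu'$ is admissible.
\item[(ii)] If $u'\in\fu_Y$ and $u(Y)\subset Y$ for a subspace $Y$, then $uu'u$ and $uu'-u'u$ lie in $\fu_Y$.
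\end{itemize}
\end{lm}

\begin{proof}
(i) The commutator of $1+au$ and $1+bu'$ is $1+ab\,uu'$.

(ii) Conjugating by $1+au$, we see that $u'+a(uu'-u'u)-a^2uu'u$ lies in the $F$-space $\fu_Y$ for infinitely many $a$.
\end{proof}

\begin{lm}[Finding a transvection]\label{lm:transvection}
If two distinct translates of $W$ have nonzero intersection, then $\fu_W$ contains an element of rank one.
\end{lm}

\begin{proof}
Let $k-j>0$ be the largest dimension of the intersection of two distinct translates, so that $1\leq j\leq d$. Let $W_1,W_2$ be any two translates whose intersection $I$ has this dimension. We claim:
\begin{equation}\label{eq:max}
\text{if $u\in\fu_{W_1}$ and $u(x)\in I$ for one $x\in W_2\setminus I$, then $u(W_2)\subset I$.}
\end{equation}
Indeed, take $a\neq0$ with $1+au\in\Delta$. Then $(1+au)W_2$ contains $I+Fx$, so it equals $W_2$ by maximality. Hence $u(W_2)\subset W_1\cap W_2$.

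Fix $x\in W_2\setminus I$, and choose $u\in\fu_{W_1}$ with $0\neq u(x)\in I$. By \eqref{eq:max}, $u$ preserves $W_2$, and $\dim u(W_2)\leq j$. If $u(V)\not\subset W_2$, choose $u'\in\fu_{W_2}$ that sends a vector of $u(V)$ to $x$, and put $c=uu'u$. Otherwise choose $u'\in\fu_{W_2}$ with $x$ in its image, and put $c=uu'-u'u=uu'$. In both cases Lemma \ref{lm:products}(ii) shows that $c$ is a nonzero element of $\fu_{W_2}$, and its rank is at most $j$. It remains to prove that $j=1$.

Let $c'=\gamma c\gamma^{-1}$, where $\gamma\in\Delta$ is such that $\im c'$ and $\ker c'$ are in general position with respect to $W$. Take $a\neq0$ with $1+ac'\in\Delta$. The translate $(1+ac')W$ meets $W$ in $J=W\cap\ker c'$, whose codimension in $W$ is the rank of $c$. By maximality, this rank is $j$. The image $Y$ of $(1+ac')W$ in $V/W$ is the image of $\im c'$. By \eqref{eq:max}, the natural map
\[
\fu_W\longrightarrow\Hom(Y,W/J)
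\]
has rank at most $j$.

The flags $\im c'\subset\ker c'$ obtained in this way are Zariski dense in their flag variety. So the pairs $(Y,J)$ are Zariski dense in $\mathrm{Gr}(j,V/W)\times\mathrm{Gr}(k-j,W)$, and the rank is at most $j$ for every pair $(Y,J)$.

Suppose that $j\geq2$, and take $Y$ containing independent vectors $x_1,x_2$. Evaluation at $x_1$ maps $\fu_W$ onto $W/J$, which has dimension $j$. So $u(x_1)\in J$ implies $u(x_2)\in J$, for every $J$ and every $u\in\fu_W$. Since $0<\dim J<k$, it follows that $u(x_2)\in F\cdot u(x_1)$ for all $u$. Then $u(x_1)\mapsto u(x_2)$ is a well-defined endomorphism of $W$ that preserves every line, hence a scalar $b$. Thus $\fu_W$ kills $x_2-bx_1$, although $W$ is cuspidal.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:criterion}]
Suppose that we are not in the exceptional case. After passing to the dual if $k<d$, two distinct translates of $W$ have nonzero intersection. By Lemma \ref{lm:transvection}, $\fu_W$ contains an element of rank one. This property is also preserved by duality, so we may now assume $d\geq2$ instead. The element of rank one kills a nonzero vector of $V/W$. Evaluation at that vector is surjective and not injective, so $\dim\fu_W>k$.

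For $0\neq v\in V$, let $\Theta_v$ be the space of $\xi\in v^\perp$ such that $v\otimes\xi$ is admissible. The pairs $(Fv,F\xi)$ with $0\neq\xi\in\Theta_v$ are Zariski dense in the variety of incident point--hyperplane pairs. For $v\notin W$, the spaces $\{u\in\fu_W:u(v)=0\}$ have constant positive dimension. So for a general such pair we have $\xi|_W\neq0$, and there is a $u\in\fu_W$ with $u(v)=0$ and $\xi\circ u\neq0$. By Lemma \ref{lm:products}(i), $\xi\circ u\in\Theta_v$. This form vanishes on $W$, so $m=\dim\Theta_v\geq2$.

Let $v'=\gamma v$ for a general $\gamma\in\Delta$. Then some $\xi'\in\Theta_{v'}$ satisfies $\xi'(v)=1$, and $\dim(\Theta_v\cap\Theta_{v'})=\max(0,2m-r)$. If $\eta\in\Theta_v$ and $\eta(v')=0$, then $(v'\otimes\xi')(v\otimes\eta)=v'\otimes\eta$ is admissible by Lemma \ref{lm:products}(i). Hence $m-1\leq\max(0,2m-r)$, which forces $m=r-1$. That is, $\Theta_v=v^\perp$.

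Choose a basis of $V$ that consists of translates of $v$. In this basis all elementary matrices $E_{ij}$ with $i\neq j$ are admissible. So the groups $A_{ij}=\{a\in A:1+aE_{ij}\in\Delta\}$ have finite index in $A$, and $A_{ij}A_{jl}\subset A_{il}$ for distinct $i,j,l$. Therefore $A_{il}$ is a module over the subring generated by $A_{ij}A_{ji}$. This subring has finite index in $A$, so its conductor is a nonzero ideal of $A$. It follows that all $A_{il}$ contain a common nonzero ideal $\fa$.

For $r\geq3$, the matrices $1+aE_{ij}$ with $a\in\fa$ generate a subgroup of finite index in $\SL_r(A)$. Indeed, this subgroup contains the relative elementary group of level $\fa^2$ by \cite{Ti}, and the latter has finite index by \cite{BMS}. Since $\SL_r(A)$ is commensurable with $\SL(L)$, we are done.
\end{proof}

\appendix
\renewcommand{\thesection}{\Roman{section}}

\section{Algebraic relations among characters of a lattice}\label{app}

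We keep the notation of Section \ref{ssc:char}, and put $W=\Lambda\otimes_AF$ and $K=\End(\psi)\otimes_AF$. For $\chi\in\widehat\Lambda^d$ we write $c(\chi)$ for the column $(c_{\chi_i})_i\in\CC^d$.

\begin{prop}[Manin--Mumford for the adjoint]\label{prop:MM}
Let $P_1,\dots,P_n$ be row vectors in $\CC[\tau^{\pm1}]^d$, and let
\[
\calS=\{\chi\in\widehat\Lambda^d:P_j(c(\chi))=0\text{ for all }j\}.
\]
Then there is a $K$-subspace $B\subset K^d$ such that $\calS^\perp$ is commensurable with $\Lambda^d\cap(B\otimes_KW)$.
\end{prop}

As in Lang's approach to the Manin--Mumford conjecture \cite{La}, we use homotheties in the image of a Galois representation. Here it is the $\infty$-adic representation constructed by Yu \cite{Yu}. Recall that $\psi$ extends to a continuous embedding $F_\infty\to\CC(\!(\tau^{-1})\!)$. Let $\FF_q$ be the field of constants of $F$. We need the following special case of Zywina's open image theorem.

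\begin{thm}[Zywina {\cite[Theorem 1.2]{Zy}}]\label{thm:zywina}
Let $\psi$ be defined over a finitely generated extension $F_0$ of $F$. Let $u$ be a nonzero $\FF_q$-linear Laurent series in $\tau^{-1}$ over $F_0^{\mathrm{sep}}$ with $u^{-1}\psi_au\in\Fb(\!(\tau^{-1})\!)$ for all $a\in A$. Then for every $a\in\calO^\times$ close enough to $1$ there is a $\varsigma\in\Gal(F_0^{\mathrm{sep}}/F_0\Fb)$ with $\varsigma(u)=\psi_au$.
\end{thm}

The group $\widehat\Lambda$ is the quotient of the Pontryagin dual $\widehat W$ of $W_\infty$ by a discrete subgroup. We identify a small $\calO$-lattice $\calN$ in the $F_\infty$-vector space $\widehat W$ with an open subgroup of $\widehat\Lambda$. After rescaling $\Lambda$, we assume that $\psi_T$ is monic, of degree $h$ in $\tau$.

\begin{lm}[A B\"ottcher coordinate]\label{lm:bottcher}
There is a convergent series $\beta\in1+\CC[\![\tau]\!]\tau$ with the following properties, where $[a]=\beta\psi_a^*\beta^{-1}$.
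\begin{itemize}
\item[(i)] $[T^{-1}]=\tau^h$, and $[a]\in\FF_{p^h}[\![\tau]\!]$ for all $a\in\calO$.
\item[(ii)] If $\calN$ is small enough, then $\beta(c_{a\chi})=[a](\beta(c_\chi))$ for all $a\in\calO$ and $\chi\in\calN$.
\item[(iii)] Fix a finite subset of $\CC$. For every $a\in\calO^\times$ close enough to $1$, there is a field automorphism $\varsigma$ of $\CC$ that fixes this subset and $\Fb$ pointwise and satisfies $\varsigma(\beta^{-1})=\beta^{-1}[a]$.
\end{itemize}
\end{lm}

\begin{proof}
Write $\tau^h\psi_T^*=1+\sum_{j\geq1}a_j\tau^j$. For $\beta=\sum b_m\tau^m$ with $b_0=1$, the equation $\tau^h\beta\psi_T^*=\beta$ reads
\[
b_m-b_m^{p^h}=\sum_{j\geq1}b_{m-j}^{p^h}\,a_j^{p^{m-j}}.
\]
We solve these separable equations recursively, choosing $\beta$ to be $\FF_q$-linear. By induction $|b_m|\leq C^{p^m}$, where $C=\max(1,|a_1|,\dots,|a_h|)$. So $\beta$ and $\beta^{-1}$ converge near $0$. Each $[a]$ commutes with $\tau^h$, which gives (i).

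For $a=T^{-1}$, assertion (ii) follows from Lemma \ref{lm:char}(ii) once $\calN$ is small. For any given $a\in A[T^{-1}]\cap\calO$, it follows in the same way for $\chi$ close enough to $0$. Replacing $\chi$ by $T^{-1}\chi$ raises both sides to the power $p^h$, so it then holds on all of $\calN$. Such elements $a$ are dense in $\calO$, and both sides are continuous in $a$.

For (iii), apply Theorem \ref{thm:zywina} to $u=\beta^*$ and $a^{-1}$, with $F_0$ containing the finite subset. Taking adjoints gives $\varsigma(\beta)=\beta\psi^*_{a^{-1}}$. Extend $\varsigma$ to $\CC$.
\end{proof}

\begin{lm}[Limit directions]\label{lm:limit}
Let $P\in\CC[\tau^{\pm1}]^d$, and let $\calN$ be small enough. Suppose that $\chi_i\to\chi$ in $\calN^d$, that $n_i\to\infty$, and that $P(c(T^{-n_i}\chi_i))=0$ for all $i$. Then $P(c(b\chi))=0$ for all small $b\in\calO$.
\end{lm}

\begin{proof}
We may assume $P\in\CC[\tau]^d$. Write $S=P\beta^{-1}=\sum_ms_m\tau^m$, with rows $s_m\in\CC^d$. There is a $C\geq1$ with $|s_m|\leq C^{p^m}$. Take $\calN$ so small that $C|\beta(c_\eta)|\leq1/2$ for $\eta\in\calN$. Put $x_i=\beta(c(\chi_i))$ and $x=\beta(c(\chi))$. By Lemma \ref{lm:bottcher}, the hypothesis says that $S(\tau^{hn_i}x_i)=0$. Taking roots,
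\begin{equation}\label{eq:roots}
\sum_m\tau^{-hn_i}(s_m)\cdot\tau^m(x_i)=0,
\end{equation}
and these series converge uniformly in $i$.

Fix a nonprincipal ultrafilter. Let $\CC'\supset\CC$ be the valued field of bounded sequences modulo those that tend to $0$ along it. The map $\iota(b)=(\tau^{-hn_i}(b))_i$ is a field embedding $\CC\to\CC'$ with $|\iota(b)|=1$ for all $b\neq0$. It restricts on $\Fb$ to an element $\sigma\in\Gal(\Fb/\FF_{p^h})$. By \eqref{eq:roots},
\[
\sum_m\iota(s_m)\cdot\tau^m(x)=0.
\]

Let $b_\nu\in\CC$ be finitely many elements that are linearly independent over $\Fb$. Every nontrivial $\Fb$-linear combination of the $\iota(b_\nu)$ has absolute value $1$. As $\Fb$ maps onto the residue field of $\CC$, we get $|\sum\iota(b_\nu)z_\nu|=\max|z_\nu|$ for all $z_\nu\in\CC$. Consequently, for any $\Fb$-linear form $l\colon\CC\to\Fb$ and arbitrary finite families $b_\nu,z_\nu\in\CC$,
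\[
\Big|\sum\sigma(l(b_\nu))z_\nu\Big|\leq\Big|\sum\iota(b_\nu)z_\nu\Big|.
\]
Put $S_l=\sum l(s_m)\tau^m\in\Fb[\![\tau]\!]^d$. Applying the inequality to partial sums, we find $\sigma(S_l)(x)=0$ for every $l$.

Let $a$ be close to $1$, and let $\varsigma$ be as in Lemma \ref{lm:bottcher}(iii), fixing the coefficients of $P$. Then $\varsigma(S)=S[a]$, so $S_{l\circ\varsigma}=S_l[a]$. Hence $\sigma(S_l)([a]x)=0$. By subtraction, $\sigma(S_l)([b]x)=0$ for all $l$ and all $b$ in a nonzero ideal $\fa\subset\calO$.

Replacing $b$ by $T^{-n}b$ and taking $p^{hn}$-th roots changes $\sigma$ into $\tau^{-hn}\sigma$. These automorphisms, for $n\geq0$, are dense in $\Gal(\Fb/\FF_{p^h})$. By continuity, $S_l([b]x)=0$ for all $l$ and all $b\in\fa$.

The rows in $\Fb[\![\tau]\!]^d$ that vanish on all the vectors $[b]x$ with $b\in\fa$ form a saturated left submodule. It is therefore the row space of an idempotent matrix $\Pi$ over $\Fb[\![\tau]\!]$. We have $S_l\Pi=S_l$ for all $l$, so $S\Pi=S$. For small $b$ we conclude that
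\[
P(c(b\chi))=S([b]x)=S(\Pi([b]x))=0.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:MM}]
The ring $\mathcal{R}=\CC[\tau^{\pm1}]$ is a left and right principal ideal domain. Let $\mathcal{Q}$ be its skew field of fractions.

We first check that the centralizer of $\psi^*(A)$ in $\mathcal{Q}$ consists of the adjoints of the elements of $K$. Let $g$ be in the centralizer. The left ideal $\{f\in\mathcal{R}:fg\in\mathcal{R}\}$ is stable under right multiplication by $\psi^*(A)$. The kernel of a generator is thus a finite $A$-module, and so the ideal contains some $\psi_a^*\neq0$. The adjoint of $\psi_a^*g$ lies in $\mathcal{R}$ and commutes with $\psi(A)$. If its lowest term has degree $i$, then $T^{p^i}=T$, so $i=0$. It is therefore an endomorphism of $\psi$.

Let $\mathcal{P}\subset\mathcal{Q}^d$ be the left span of the rows $P_j\psi_a^*$ with $a\in A$. Conjugation by $\psi_a^*$ preserves $\mathcal{P}$, so it fixes the reduced echelon basis of $\mathcal{P}$. Hence $\mathcal{P}$ has a basis $\alpha_1^*,\dots,\alpha_e^*$ with $\alpha_\nu\in\End(\psi)^d$. Let $B$ be the $K$-span of the $\alpha_\nu$. Define $\alpha_\nu\chi=\sum_i\chi_i\circ\alpha_{\nu i}$, so that $c_{\alpha_\nu\chi}=\alpha_\nu^*(c(\chi))$. Let $\calS_B\subset\widehat\Lambda^d$ be the common kernel of the $\alpha_\nu$. Its annihilator $\sum_\nu\alpha_\nu\Lambda$ has finite index in $\Lambda^d\cap(B\otimes_KW)$. So it suffices to show that $\calS$ and $\calS_B$ are commensurable.

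A nonzero left multiple of $P_j$ lies in $\sum_\nu\mathcal{R}\alpha_\nu^*$. So $P_j\circ c$ takes finitely many values on $\calS_B$, and $\calS\cap\calS_B$ is open in $\calS_B$.

Let $E\subset\widehat W^d$ be the common kernel of the $\alpha_\nu$, viewed as $F_\infty$-linear maps. Take $\calN$ so small that $E\cap\calN^d\subset\calS$, and write $\calN^d=(E\cap\calN^d)\oplus\calN'$ as $\calO$-modules. We must show that $\calS\cap\calN'$ is finite.

If it is not, it contains elements $T^{-n_i}\chi_i$ with $n_i\to\infty$ and $\chi_i\in\calN'\setminus T^{-1}\calN'$. We may assume that $\chi_i\to\chi$, and then $\chi\notin E$. By Lemma \ref{lm:limit}, each $P_j\psi_a^*$ vanishes on $c(b\chi)$ for small $b$. For each $\nu$ there is a nonzero $f\in\mathcal{R}$ such that $f\alpha_\nu^*$ is an $\mathcal{R}$-linear combination of finitely many of these rows. Thus $c_{b\alpha_\nu\chi}$ lies in the finite set $\ker f$ for all small $b$. Since $c$ is injective, $\alpha_\nu\chi=0$ in $\widehat W$. So $\chi\in E$, a contradiction.
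\end{proof}

\end{document}
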